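\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Asymptotics of pairs of spectral projections and Widom's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the distribution of the angles between spectral subspaces of two
semiclassical observables whose energy surfaces meet transversally. The answer
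is Widom's formula, with a coefficient given by the Poisson bracket of the
symbols along the intersection. It holds for Berezin--Toeplitz and Weyl
quantization, in every dimension and without integrability. It gives the leading
asymptotics of the entanglement entropy of free fermions in an external
potential, as conjectured by Deleporte and Lambert.
\end{abstract}

\section{Introduction}

Let $h>0$, and let $P$ and $Q$ be the orthogonal projections of $L^2(\R)$ which
confine the momentum $-ih\partial_x$ and the position $x$ to two bounded
intervals. Landau and Widom \cite{LW} showed that, as $h\to0$, the number of
eigenvalues of $PQP$ in a compact subinterval of $(0,1)$ is of order
$\log(1/h)$, and that their distribution is described by the functional
\begin{equation}\label{I}
I(F):=\frac1{4\pi^2}\int_0^1\frac{F(t)}{t(1-t)}\,dt\,.
\end{equation}
Widom \cite{Wid} conjectured the corresponding formula in $\R^n$, and Sobolev
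\cite{Sob} proved it. In that problem one projection is a function of momentum
alone and the other of position alone. Theorems~\ref{main} and \ref{fermi} below
extend the formula to spectral projections of two general observables.

Let $(M,\omega)$ be a symplectic manifold of dimension $2n$, with Liouville
measure $dv$, quantized in one of the following two ways.
\begin{itemize}
\item[(T)] $M$ is compact K\"ahler, $L$ is a holomorphic Hermitian line bundle
with $\frac{i}{2\pi}R^L=\omega$, $h=1/(2\pi p)$ for $p\in\N^*$, and $\Op(f)$ is
the Berezin--Toeplitz operator of $f$ on $H^0(M,L^p)$.
\item[(W)] $M=\R^{2n}$, and $\Op(f)$ is the semiclassical Weyl quantization of
$f$ on $L^2(\R^n)$.
\end{itemize}
Let $A$ and $B$ be self-adjoint semiclassical operators in the sense of
Definition~\ref{defA}, with principal symbols $a$ and $b$, and set
\begin{equation}
P:=\one_{(-\infty,0]}(A)\,,\qquad Q:=\one_{(-\infty,0]}(B)\,,\qquad
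\Sigma:=\{a=b=0\}\,.
\end{equation}
We make three assumptions:
\begin{itemize}
\item[(H1)] the set $\{a\leq\delta_0\}$ is compact for some $\delta_0>0$;
\item[(H2)] $da\neq0$ on $\{a=0\}$, and $db\neq0$ on $\{b=0\}\cap\{a\leq0\}$;
\item[(H3)] $da\wedge db\neq0$ on $\Sigma$.
\end{itemize}
The Poisson bracket $\{a,b\}$ may vanish on $\Sigma$. Write
$dv_\Sigma=\delta(a)\delta(b)\,dv$ for the Leray measure of $\Sigma$, and put
\begin{equation}
\Phi:=\int_\Sigma|\{a,b\}|\,dv_\Sigma\,.
\end{equation}
This is the unsigned symplectic volume of $\Sigma$. For $n=1$ it is the number
of points of $\Sigma$. We denote by $\|\cdot\|_q$ the Schatten quasi-norm of
order $q>0$. A Borel function $F:[0,1]\to\C$ is called \emph{admissible} if it
is continuous almost everywhere and $|F(t)|\leq C(t(1-t))^\gamma$ for some
$C,\gamma>0$.

\begin{theorem}\label{main}
Assume \textup{(H1)--(H3)}. For every $q>0$ we have, as $h\to0$,
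\begin{equation}\label{commbound}
\|[P,Q]\|_q^q=O\big(h^{1-n}\log(1/h)\big)\,.
\end{equation}
For every admissible function $F$ we have
\begin{equation}\label{mainfla}
\Tr F(PQP)=(2\pi h)^{1-n}\log(1/h)\,\big(\Phi\,I(F)+o(1)\big)\,.
\end{equation}
\end{theorem}

Theorem~\ref{main} is proved in Section~\ref{proofmain}. If $F$ is H\"older
continuous and only $F(0)=0$ is assumed, the theorem applies to $F(t)-F(1)t$. It
then gives the correction to the volume term $F(1)\Tr(PQ)$.

The second result concerns the Schr\"odinger operator $H=-h^2\Delta+V$ on
$\R^n$, defined by its quadratic form, and its Fermi projection
$\Pi=\one_{(-\infty,\mu]}(H)$. Let $V$ be locally integrable and bounded below.
Assume that, for some $\epsilon>0$, the set $\{V\leq\mu+4\epsilon\}$ is contained
in a compact set near which $V$ is smooth, and that $dV\neq0$ on $\{V=\mu\}$. Let
$\Omega\subset\R^n$ be a bounded open set whose boundary is smooth and is
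transverse to, or disjoint from, the hypersurface $\{V=\mu\}$. With
$\varpi_{n-1}$ the volume of the unit ball of $\R^{n-1}$, set
\begin{equation}
C_\Omega:=2\varpi_{n-1}\int_{\partial\Omega\cap\{V<\mu\}}(\mu-V)^{\frac{n-1}2}\,.
\end{equation}
For $r>0$, the R\'enyi entanglement entropy of the Fermi sea relative to
$\Omega$ is $S_r:=\Tr s_r(\one_\Omega\Pi\one_\Omega)$, where
$s_r(t)=(1-r)^{-1}\log(t^r+(1-t)^r)$ for $r\neq1$ and
$s_1(t)=-t\log t-(1-t)\log(1-t)$.

\begin{theorem}\label{fermi}
For every admissible function $F$ we have, as $h\to0$,
\begin{equation}\label{fermifla}
\Tr F(\one_\Omega\Pi\one_\Omega)
=(2\pi h)^{1-n}\log(1/h)\,\big(C_\Omega\,I(F)+o(1)\big)\,.
\end{equation}
In particular, for every $r>0$,
\begin{equation}\label{entropy}
S_r=(2\pi h)^{1-n}\log(1/h)\,\Big(\frac{1+r}{24\,r}\,C_\Omega+o(1)\Big)\,.
\end{equation}
\end{theorem}

Theorem~\ref{fermi} is proved in Section~\ref{prooffermi}. For a
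translation-invariant Fermi gas, the entropy formula was predicted by Gioev and
Klich \cite{GK} and proved by Leschke, Sobolev and Spitzer \cite{LSS}. For a
fixed operator and a dilated domain, related formulas were obtained by Pfirsch
and Sobolev \cite{PS} for periodic potentials on the line, and by M\"uller and
Schulte \cite{MS} for compactly supported potentials.

The closest earlier work is that of Deleporte and Lambert \cite{DL}. For
$\Omega\Subset\{V<\mu\}$ they proved \eqref{fermifla} for $F(t)=t(1-t)$, which
gives the variance of the number of particles in $\Omega$. They also obtained
upper and lower bounds on $S_1$, which do not match, and conjectured the formula
for general test functions. To our knowledge that conjecture has remained open.
Theorem~\ref{fermi} proves it, and allows $\Omega$ to cross the boundary of the
classically allowed region.

In the setting (T), Shabtai \cite{Sha} studied the commutator of spectral
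projections of two spin operators, whose norm tends to $1/2$. We show in
Section~\ref{GZ} that this limit holds whenever $\Phi\neq0$, and we obtain the
distribution of singular values of blocks of unitary matrices in Gelfand--Zetlin
bases. Our problem differs from the one solved by Charles and Estienne
\cite{CE}, who consider a single Toeplitz operator with discontinuous symbol and
find no logarithm.

The local model in the proof has a counterpart in the work of Ioos \cite{Ioos} on matrix elements
in Gelfand--Zetlin bases, which builds on \cite{BPU,Cha10}. There, a matrix
element between the eigenbases of two quantum integrable systems is a sum over
the intersection points of the corresponding classical fibres. Each point
contributes a phase given by a symplectic area, and an amplitude given by a
determinant of Poisson brackets to the power $-1/2$.

Consider what this says for $n=1$, near a point of $\Sigma$ where $\{a,b\}=c$.
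Write the eigenvalues of $A$ and $B$ as $\alpha x$ and $\beta y$, with
$\alpha\beta=h$. Up to terms depending on one eigenvalue only, the area is
$hxy/c$ to leading order. The transition matrix is thus locally the Fourier
kernel
\begin{equation}\label{kernel}
(2\pi|c|)^{-1/2}\,e^{ixy/c}\,.
\end{equation}
Without integrability, eigenvectors are no longer Lagrangian states, and the
theorem of \cite{Ioos} cannot be applied. We prove directly, in
Theorem~\ref{universal}, that its conclusion \eqref{kernel} survives in every
dimension once the matrix elements are summed over windows of widths $\alpha$ and
$\beta$. Each dyadic value of $\alpha$ between $h$ and $1$, away from the two
ends, then makes the same contribution to \eqref{mainfla}. This produces the
logarithm.

Section~\ref{quant} recalls the semiclassical calculus and establishes Weyl laws
in small windows. Its commutator argument for short-time traces is classical in
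spirit, see \cite{Ivr}. Section~\ref{schatten} proves \eqref{commbound}.
Section~\ref{trans} establishes the local model and deduces \eqref{mainfla}. The
passage from polynomials to general test functions through Schatten quasi-norms
follows \cite{LSS}. Section~\ref{appl} contains the applications. We do not treat
tangencies between the two energy surfaces, and we give no rate for the error
terms.

\section{Semiclassical quantization}\label{quant}

This section collects the facts about the two quantizations that we use, and
derives from them estimates on the joint spectral distribution of $A$ and $B$.
The Fourier transform is $\hat f(s)=\int f(t)e^{-ist}dt$.

\subsection{Berezin--Toeplitz and Weyl calculus}

Let $\cS$ be the Fr\'echet space $C^\infty(M)$ in case (T), and the space of
smooth functions bounded with all their derivatives in case (W). In both cases
$\Op(1)=1$, $\Op(f)^*=\Op(\bar f)$ and $\|\Op(f)\|=O(1)$. There are
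bidifferential operators $C_j$ such that, for every $N$,
\begin{equation}\label{product}
\Op(f)\Op(g)=\sum_{j<N}h^j\Op(C_j(f,g))+O(h^N)
\end{equation}
in operator norm, with $C_0(f,g)=fg$ and $C_1(f,g)-C_1(g,f)=i\{f,g\}$. This
fixes the sign of the bracket. If $f$ is supported in a compact set $K$, then
\begin{equation}\label{trace}
\|\Op(f)\|_1=O(h^{-n})\,,\qquad
\Tr\Op(f)=(2\pi h)^{-n}\Big(\int_Mf\,dv+O(h)\Big)\,.
\end{equation}
If $f$ or $g$ is supported in $K$, the remainder in \eqref{product} is
$O(h^{N-n})$ in trace norm. See \cite[Chap.~7]{MM} for (T) and
\cite[Chap.~7 and 9]{DS} for (W). By the Banach--Steinhaus theorem, these
estimates are uniform on bounded subsets of $\cS$.

\begin{defi}\label{defA}
A \emph{semiclassical operator} is a family $T=(T_h)$ for which there are
$t_j\in\cS$ such that $T=\sum_{j<N}h^j\Op(t_j)+O(h^N)$ in operator norm for
every $N$. Its \emph{principal symbol} is $\sigma(T)=t_0$, and the set of these
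operators is denoted by $\cA$. For $K\subset M$ compact, we write $T\in\cA_K$ if
all the $t_j$ are supported in $K$ and the remainders are $O(h^{N-n})$ in trace
norm. A subset of $\cA$ or $\cA_K$ is \emph{bounded} if each $t_j$ stays in a
bounded subset of $\cS$ and each remainder estimate is uniform.
\end{defi}

The following properties are standard. The first restates \eqref{product}. The
second is Egorov's theorem, which follows from \eqref{product} by iterating
Duhamel's formula. For the third, see \cite{Cha03} in case (T) and
\cite[Thm.~8.7]{DS} in case (W).

\begin{prop}\label{calculus}
\begin{enumerate}
\item $\cA$ is a $*$-algebra, $\cA_K$ is an ideal, and $\sigma$ is
multiplicative. For $S,T\in\cA$, the operator $(ih)^{-1}[S,T]$ belongs to $\cA$,
has symbol $\{\sigma(S),\sigma(T)\}$, and belongs to $\cA_K$ if $T$ does. These
operations preserve bounded sets.
\item If $S\in\cA$ is self-adjoint, $|s|\leq1$ and $T$ stays in a bounded subset
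of $\cA$, then so does $e^{-isS/h}Te^{isS/h}$. Its symbol is $\sigma(T)$
transported by the Hamiltonian flow of $\sigma(S)$.
\item If $S\in\cA$ is self-adjoint and $\theta\in C_c^\infty(\R)$, then
$\theta(S)\in\cA$. Its symbol is $\theta(\sigma(S))$, and all its coefficients
are supported in $\sigma(S)^{-1}(\supp\theta)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{decay}
Let $A_1,\dots,A_k\in\cA$ be self-adjoint, with symbols $a_j$ whose
differentials are linearly independent on a compact set $K$. There is $s_0>0$
such that, for every $T\in\cA_K$ and every $N$,
\begin{equation}
\big|\Tr(e^{iu_1A_1}\cdots e^{iu_kA_k}\,T)\big|\leq C\,h^{-n}(1+|u|)^{-N}
\qquad\text{for }|u|\leq s_0/h\,.
\end{equation}
\end{prop}

\begin{proof}
Write $U$ for the product of exponentials. By \eqref{trace} we may assume
$|u|\geq1$. Given a point of $K$ and a unit vector $e\in\R^k$, there is a real
$w\in C_c^\infty(M)$ with $\sum_je_j\{w,a_j\}=2$ at that point. By compactness
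and a partition of unity, it therefore suffices to treat the case where $u/|u|$
stays in a small set of directions, $T\in\cA_{K'}$, and
$\sum_j(u_j/|u|)\{w,a_j\}\geq1$ on $K'$ for a fixed $w$.

Put $W=\Op(w)$ and $Z_u=(h|u|)^{-1}(U^{-1}WU-W)$. For each $j$ we have
\[
e^{-isA_j/h}We^{isA_j/h}-W
=\int_0^se^{-irA_j/h}\,\frac ih[W,A_j]\,e^{irA_j/h}\,dr\,.
\]
By Proposition~\ref{calculus}, $Z_u$ stays in a bounded subset of $\cA$ for
$h|u|\leq1$, and $\sigma(Z_u)=-\sum_j(u_j/|u|)\{w,a_j\}+O(h|u|)$. Choose $s_0$ so
that $|\sigma(Z_u)|\geq1/2$ on $K'$ when $h|u|\leq s_0$. Dividing by
$\sigma(Z_u)$ order by order, we find $S_u$ in a bounded subset of $\cA_{K'}$
with $Z_uS_u=T+O(h^N)$ in trace norm. By cyclicity of the trace,
\[
\Tr(UZ_uS_u)=\frac{\Tr(WUS_u)-\Tr(UWS_u)}{h|u|}
=\frac1{|u|}\Tr\big(U\,h^{-1}[S_u,W]\big)\,.
\]
The operator $h^{-1}[S_u,W]$ stays in a bounded subset of $\cA_{K'}$, so the
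argument can be repeated. After $N$ steps we get
$|\Tr(UT)|\leq Ch^{-n}|u|^{-N}+O(h^N)$. This suffices, since $|u|\leq s_0/h$.
\end{proof}

\subsection{Weyl laws in small windows}

From now until the end of Section~\ref{trans}, $A$ and $B$ satisfy (H1)--(H3)
and $h$ is small. Multiplying $A$ by a positive constant changes neither $P$ nor
$\Phi$, so we assume $\|A\|\leq1$. Fix $\delta>0$ with $5\delta\leq\delta_0$, so
small that on $\{a\leq4\delta\}$ we have $da\neq0$ where $|a|\leq4\delta$,
$db\neq0$ where $|b|\leq4\delta$, and $da\wedge db\neq0$ where both inequalities
hold.

Let $t\in C_c^\infty(M)$ be real and equal to $1$ near $\{a\leq5\delta\}$. By
Proposition~\ref{calculus}, $(1-\Op(t))\one_{(-\infty,4\delta]}(A)=O(h^\infty)$
in norm. Hence
\begin{equation}\label{rank}
\operatorname{rank}\one_{(-\infty,4\delta]}(A)\leq4\|\Op(t)\|_2^2=O(h^{-n})\,.
\end{equation}
If $\theta\in C_c^\infty(\R)$ is supported in $(-\infty,4\delta]$, it follows
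that $\theta(A)=\Op(t)\theta(A)+O(h^\infty)$ in trace norm. Thus
$\theta(A)\in\cA_K$ with $K=a^{-1}(\supp\theta)$.

Fix $\theta\in C_c^\infty(\R)$ with values in $[0,1]$, supported in
$[-4\delta,4\delta]$ and equal to $1$ on $[-2\delta,2\delta]$.

\begin{prop}\label{weyl}
For $h\leq\alpha\leq2\delta$ and $\beta\geq h$, we have
\begin{align}
\Tr\one_{[-\alpha,\alpha]}(A)&\leq Ch^{-n}\alpha\,,\label{w1}\\
\|\one_{(-\infty,2\delta]}(A)\,\one_{[-\beta,\beta]}(B)\|_2^2
&\leq Ch^{-n}\beta\,,\label{w2}\\
\|\one_{[-\alpha,\alpha]}(A)\,\one_{[-\beta,\beta]}(B)\|_2^2
&\leq Ch^{-n}\alpha\beta\,.\label{w3}
\end{align}
\end{prop}

\begin{proof}
For $\beta\geq2\delta$, \eqref{w2} follows from \eqref{rank} and \eqref{w3} from
\eqref{w1}, so we assume $\beta\leq2\delta$. Choose a Schwartz function
$\varphi\geq0$ with $\varphi\geq1$ on $[-1,1]$ and $\hat\varphi$ supported in
$[-s_0/2,s_0/2]$. Here $s_0$ is valid for the three applications of
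Proposition~\ref{decay} made below.

The trace of a product of two positive operators is increasing in each factor.
The left side of \eqref{w3} is therefore at most
\[
\Tr\big(\varphi(A/\alpha)\varphi(B/\beta)T\big)
=\frac{\alpha\beta}{4\pi^2}\iint\hat\varphi(\alpha u_1)\hat\varphi(\beta u_2)
\Tr(e^{iu_1A}e^{iu_2B}T)\,du\,,
\]
where $T=\theta(B)\theta(A)\in\cA_K$ and $K=\{|a|\leq4\delta,\,|b|\leq4\delta\}$.
The integrand vanishes for $|u|>s_0/h$, so Proposition~\ref{decay} gives
\eqref{w3}.

The other two bounds are proved in the same way with $k=1$. For \eqref{w1}, use
the operator $A$ and $T=\theta(A)$. For \eqref{w2}, use the operator $B$ and
$T=\theta(B)\theta_1(A)$, where $\theta_1\in C_c^\infty(\R)$ is nonnegative,
supported in $(-\infty,4\delta]$ and equal to $1$ on $[-1,2\delta]$.
\end{proof}

\begin{prop}\label{localweyl}
Let $f,g\in C_c^\infty(\R)$, $T\in\cA$ and $0<\varepsilon<1/2$. As $h\to0$,
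uniformly for $\alpha,\beta\in[h^{1-\varepsilon},h^\varepsilon]$,
\begin{equation}
\Tr\big(f(A/\alpha)g(B/\beta)T\big)=\frac{\alpha\beta}{(2\pi h)^n}
\Big(\hat f(0)\hat g(0)\int_\Sigma\sigma(T)\,dv_\Sigma+o(1)\Big)\,.
\end{equation}
\end{prop}

\begin{proof}
For small $h$, the trace does not change if $T$ is replaced by
$T_1=\theta(B)T\theta(A)$, which lies in $\cA_K$ with $K$ as above. It then equals
\[
\frac{\alpha\beta}{4\pi^2}\iint\hat f(\alpha u_1)\hat g(\beta u_2)
\Tr(e^{iu_1A}e^{iu_2B}T_1)\,du\,.
\]
The region $|u|>s_0/h$ contributes $O(h^\infty)$, because
$\alpha,\beta\geq h^{1-\varepsilon}$. For fixed $u$, expanding the exponentials
in power series and using \eqref{trace} gives
\[
(2\pi h)^n\Tr(e^{iu_1A}e^{iu_2B}T_1)\longrightarrow
\int_Me^{i(u_1a+u_2b)}\sigma(T_1)\,dv\,.
\]
Proposition~\ref{decay} allows dominated convergence on $|u|\leq s_0/h$. Since
$(a,b)$ is a submersion near $K$, the image of $\sigma(T_1)\,dv$ under $(a,b)$
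has a smooth compactly supported density. Its value at the origin is
$\int_\Sigma\sigma(T)\,dv_\Sigma$, and Fourier inversion gives the result.
\end{proof}

\section{Schatten estimates}\label{schatten}

In this section we show that each dyadic window in the spectrum of $A$
contributes $O(h^{1-n})$ to $\|[P,Q]\|_q^q$. We use the inequality
$\|S+T\|_q^q\leq\|S\|_q^q+\|T\|_q^q$, valid for $0<q\leq1$ \cite{McC}.

\subsection{Products of spectral cut-offs}

\begin{prop}\label{local}
Let $(X,Y)$ be $(A,B)$ or $(B,A)$. Let $\psi\in C_c^\infty(\R)$, $N\geq1$ and
$\kappa_0>0$. If $0<\kappa\leq\kappa_0$, and $E,E'\subset\R$ are Borel sets at
distance $d>0$, then
\begin{equation}
\|\one_E(X)\,\psi(Y/\kappa)\,\one_{E'}(X)\|
\leq C\Big(\frac h{\kappa d}\Big)^N\,.
\end{equation}
\end{prop}

\begin{proof}
We have $\|\ad_X^jY\|=O(h^j)$ for $j\geq1$. Duhamel's formula gives
$\|\ad_X^Ne^{isY}\|\leq Ch^N\sum_{j=1}^N|s|^j$. By Fourier inversion,
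$\|\ad_X^N\psi(Y/\kappa)\|\leq C(h/\kappa)^N$.

Let $S$ be the operator to be estimated. The Fourier transform of the bounded
function $s\mapsto e^{isX}Se^{-isX}$ vanishes on $(-d,d)$, and the $N$-th
derivative of this function has norm at most $C(h/\kappa)^N$. Bohr's inequality
states that a bounded function with such a spectral gap is bounded by $C_Nd^{-N}$
times the supremum of its $N$-th derivative. Apply it to each matrix
coefficient.
\end{proof}

\begin{prop}\label{Sq}
Let $\varphi\in C_c^\infty(\R)$ and $q>0$. If $h\leq\alpha\leq1$,
$\alpha\supp\varphi\subset(-\infty,2\delta]$ and $\beta\geq h/\alpha$, then
\begin{equation}
\|\varphi(A/\alpha)\,\one_{[-\beta,\beta]}(B)\|_q^q\leq Ch^{-n}\alpha\beta\,.
\end{equation}
\end{prop}

\begin{proof}
Call this operator $S$, and put $m=h^{-n}\alpha\beta$ and
$E=\one_{\supp\varphi}(A/\alpha)$. For $R\geq2$, let
$Z=E\,\one_{[-R\beta,R\beta]}(B)\,E$. Then $\Tr Z\leq CRm$. This follows from
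\eqref{w3} if $\alpha\supp\varphi\subset[-2\delta,2\delta]$ and
$\alpha\leq2\delta$. Otherwise $\alpha$ is bounded below, and it follows from
\eqref{w2}.

Since $ES=S$, Proposition~\ref{local} gives
\[
\|(1-Z)S\|=\big\|E\,\one_{\R\setminus[-R\beta,R\beta]}(B)\,\varphi(A/\alpha)\,
\one_{[-\beta,\beta]}(B)\big\|\leq C_NR^{-N}\,.
\]
The projection $\Pi_R=\one_{[1/2,1]}(Z)$ has rank at most $2CRm$, and
$\|(1-\Pi_R)S\|\leq2C_NR^{-N}$. Hence at most $2CRm$ singular values of $S$
exceed $2C_NR^{-N}$. Take $Nq>1$ and sum over $R=2^j$, $j\geq1$.
\end{proof}

\subsection{The commutator}

Write $P^\perp=1-P$ and $Q^\perp=1-Q$. Fix an even function
$\chi\in C_c^\infty((-2,2))$ with values in $[0,1]$ and equal to $1$ on $[-1,1]$.

\begin{prop}\label{block}
Let $\eta\in C_c^\infty((-\infty,0))$ and $q>0$. For $h\leq\alpha\leq1$,
$\beta=h/\alpha$ and $R\geq1$, we have
\begin{align}
\big\|P^\perp Q\big(1-\chi(B/R\beta)\big)\eta(A/\alpha)\big\|_q^q
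&\leq CR^{-1}h^{1-n}\,,\label{b1}\\
\|P^\perp Q\,\eta(A/\alpha)\|_q^q&\leq Ch^{1-n}\,.\label{b2}
\end{align}
\end{prop}

\begin{proof}
These operators are uniformly bounded, so it suffices to treat $q\leq1$. Let
$\psi(t)=\one_{t<0}\,(\chi(t/2)-\chi(t))$, a smooth function supported in
$[-4,-1]$. With $\beta_j=2^jR\beta$, the operator in \eqref{b1} is the sum over
$j\geq0$ of
\[
S_j=P^\perp\psi(B/\beta_j)\,\eta(A/\alpha)\,.
\]
We have $S_j=0$ unless $\beta_j\leq\|B\|$. The distance from $(0,\infty)$ to
$\alpha\supp\eta$ is a positive multiple of $\alpha$, so Proposition~\ref{local}
gives $\|S_j\|\leq C(2^jR)^{-N}$. Proposition~\ref{Sq} gives
$\|S_j\|_{q/2}^{q/2}\leq C2^jR\,h^{1-n}$. Hence
\[
\|S_j\|_q^q\leq\|S_j\|^{q/2}\,\|S_j\|_{q/2}^{q/2}
\leq C(2^jR)^{1-Nq/2}h^{1-n}\,.
\]
Summing with $Nq\geq4$ proves \eqref{b1}. For \eqref{b2}, take $R=1$ and bound
the remaining term $P^\perp Q\chi(B/\beta)\eta(A/\alpha)$ by
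Proposition~\ref{Sq}.
\end{proof}

\begin{cor}\label{corcomm}
For every $q>0$,
$\|[P,Q]\|_q^q=2\|P^\perp QP\|_q^q=O(h^{1-n}\log(1/h))$.
\end{cor}

\begin{proof}
The equality holds because $[P,Q]=PQP^\perp-P^\perp QP$. For the estimate we may
assume $q\leq1$. Choose a smooth $\eta_1$ supported in $[-2,-1/2]$ with
$\sum_{j\in\mathbb Z}\eta_1(2^jt)=1$ for $t<0$. Then
\[
P=\sum_{0\leq j\leq\log_2(1/h)}\eta_1(2^jA)+\rho(A)\,,
\]
where $\rho$ is uniformly bounded and supported in $[-2h,0]$. Apply \eqref{b2}
to each term of the sum. The last term has rank $O(h^{1-n})$ by \eqref{w1}.
\end{proof}

\section{Quantization of transverse intersections}\label{trans}

We now compare the pair $(A,B)$, in windows with $\alpha\beta=h$, with the pair
whose transition matrix is \eqref{kernel}. Throughout this section, fix a real
function $\eta\in C_c^\infty((-2,-1))$ with $\int_0^\infty\eta(-t)^2\,dt/t=1$,
and put $F_r(t)=t^{r+1}(1-t)$ for integers $r\geq0$.

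\subsection{The flat model}

For $c\neq0$, let $x_c$ be multiplication by the variable $t$ on $L^2(\R)$, let
$y_c=-ic\,\partial_t$, and let $\tau_c=2\pi|c|\Tr$. The generalized
eigenfunctions of $y_c$ are given by \eqref{kernel}. For $c=0$, let $x_0,y_0$ be
the coordinate functions on $\R^2$ and let $\tau_0$ be the Lebesgue integral. For
all $c$, and $f,g\in C_c^\infty(\R)$,
\begin{equation}\label{modelrel}
e^{isx_c}e^{ity_c}=e^{-istc}\,e^{ity_c}e^{isx_c}\,,\qquad
\tau_c\big(f(x_c)g(y_c)\big)=\hat f(0)\hat g(0)\,.
\end{equation}

For $c\neq0$, the kernel of $g(y_c)$ is $(2\pi|c|)^{-1}\hat g((t'-t)/c)$. Thus,
if $e_1$ and $e_2$ are bounded functions with supports at distance $d\geq0$,
\begin{equation}\label{modelHS}
2\pi|c|\,\|e_1(x_c)g(y_c)e_2(x_c)\|_2^2\leq
\frac{\|e_1\|_\infty^2\|e_2\|_{L^2}^2}{2\pi}\int_{|s|\geq d/|c|}|\hat g(s)|^2ds\,.
\end{equation}
This holds for bounded $g\in L^2$. If $d>0$, it holds for any bounded $g$ whose
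Fourier transform is a function away from $0$. By the Fourier transform, it also
holds with $x_c$ and $y_c$ exchanged.

The next computation is the classical one behind \cite{LW}.

\begin{prop}\label{mellin}
Let $c\neq0$, $P_c=\one_{(-\infty,0]}(x_c)$ and $Q_c=\one_{(-\infty,0]}(y_c)$.
Then
\[
\Tr\big(\eta(x_c)F_r(P_cQ_cP_c)\eta(x_c)\big)=I(F_r)\,.
\]
\end{prop}

\begin{proof}
The kernel of $Q_c$ is
$\frac12\delta(t-t')\pm\frac i{2\pi}\,\mathrm{p.v.}\frac1{t-t'}$. The unitary
change of variable $t=-e^u$ turns $P_cQ_cP_c$ into the convolution operator on
$L^2(\R,du)$ with kernel
$\frac12\delta(u)\pm\frac i{4\pi}\,\mathrm{p.v.}\frac1{\sinh(u/2)}$. Its Fourier
multiplier is $\lambda(\xi)=\frac12(1\pm\tanh\pi\xi)$. Since
$\int\eta(-e^u)^2du=1$, the trace equals $\frac1{2\pi}\int F_r(\lambda(\xi))d\xi$.
Finally, $|\lambda'|=2\pi\lambda(1-\lambda)$.
\end{proof}

\subsection{Matrix elements in small windows}

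Fix $0<\varepsilon<1/2$. In this subsection
\begin{equation}
h^{1-\varepsilon}\leq\alpha\leq h^\varepsilon\,,\quad\beta=h/\alpha\,,\quad
x=A/\alpha\,,\quad y=B/\beta\,,\quad m=h\,(2\pi h)^{-n}\,.
\end{equation}
All limits are taken as $h\to0$, uniformly in $\alpha$. By Proposition~\ref{Sq},
\begin{equation}\label{trnorm}
\|f(x)g(y)\|_1=O(m)\qquad\text{for }f,g\in C_c^\infty(\R)\,.
\end{equation}
We write $c(z)=\{a,b\}(z)$ for $z\in\Sigma$.

When $A$ and $B$ have eigenbases, the trace in the next statement is a weighted
sum of cyclic products of matrix elements between them. The statement says that
this sum may be computed by replacing the matrix elements with \eqref{kernel}.

\begin{theorem}\label{universal}
For $f_1,g_1,\dots,f_k,g_k\in C_c^\infty(\R)$, put
$W(x,y)=f_1(x)g_1(y)\cdots f_k(x)g_k(y)$. Then
\begin{equation}
\frac1m\Tr W(x,y)\longrightarrow
\int_\Sigma\tau_{c(z)}\big(W(x_{c(z)},y_{c(z)})\big)\,dv_\Sigma(z)\,.
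\end{equation}
\end{theorem}

\begin{proof}
Let $D=(ih)^{-1}[A,B]\in\cA$, a self-adjoint operator with symbol $\{a,b\}$.
Then $[x,y]=iD$, while $[x,D]$ and $[y,D]$ are $O(h^\varepsilon)$ in norm. For
fixed $s$ and $t$, it follows that $e^{isx}ye^{-isx}=y-sD+o(1)$, and then by
Duhamel's formula that
\begin{equation}\label{approxrel}
e^{isx}e^{ity}=e^{ity}e^{-istD}e^{isx}+o(1)
\end{equation}
in norm. Moreover, $e^{isx}$ and $e^{ity}$ commute with $D$ up to $o(1)$.

Keep the factor $f_1(x)g_1(y)$, and expand the other factors by Fourier
inversion, with variables $s_j,t_j$ for $2\leq j\leq k$. Put
\[
S=\sum_js_j\,,\qquad T=\sum_jt_j\,,\qquad w=\sum_{i\leq j}s_it_j\,.
\]
By \eqref{approxrel},
\[
e^{is_2x}e^{it_2y}\cdots e^{is_kx}e^{it_ky}=e^{iTy}e^{-iwD}e^{iSx}+o(1)\,.
\]
By \eqref{trnorm}, the error contributes $o(m)$ to the trace. By cyclicity, the
main term contributes
\[
\Tr\big(e^{iSx}f_1(x)\,g_1(y)e^{iTy}\,e^{-iwD}\big)
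=m\Big(\hat f_1(-S)\hat g_1(-T)\int_\Sigma e^{-iwc(z)}dv_\Sigma(z)+o(1)\Big)\,.
\]
Here we used Proposition~\ref{localweyl}, after approximating $e^{-iwD}$ in norm
by polynomials in $D$, which is allowed by \eqref{trnorm}.

All these traces are $O(m)$ uniformly in the variables $s_j,t_j$. By dominated
convergence, $m^{-1}\Tr W(x,y)$ tends to $\int_\Sigma\Lambda(c(z))\,dv_\Sigma(z)$,
where
\[
\Lambda(c)=\int\hat f_1(-S)\,\hat g_1(-T)\,e^{-iwc}
\prod_{j=2}^k\frac{\hat f_j(s_j)\hat g_j(t_j)\,ds_j\,dt_j}{4\pi^2}\,.
\]
By \eqref{modelrel}, the same computation is exact in the flat model, and gives
$\tau_c(W(x_c,y_c))=\Lambda(c)$.
\end{proof}

We next replace smooth functions by the sharp projections.

\begin{prop}\label{sharp}
For every integer $r\geq0$,
\begin{equation}
\Tr\big(\eta(x)F_r(PQP)\eta(x)\big)=(2\pi h)^{1-n}\big(\Phi\,I(F_r)+o(1)\big)\,.
\end{equation}
\end{prop}

\begin{proof}
For any two projections $P,Q$, the operator $X=PQP^\perp$ satisfies
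$XX^*=PQP-(PQP)^2$ and $PQP\,X=X\,Q^\perp P^\perp$. Since $P\eta(x)=\eta(x)$,
this gives
\begin{equation}\label{KK}
\eta(x)F_r(PQP)\eta(x)=K^*(P^\perp Q^\perp)^rK\,,\qquad K:=P^\perp Q\,\eta(x)\,.
\end{equation}
The same identity holds in the flat model.

Call \emph{word} a finite product of bounded Borel functions of two letters $x$
and $y$. Thus $P$, $Q$ and $K$ are words. Call a word \emph{smooth} if all its
functions belong to $C_c^\infty(\R)$ and both letters occur. Fix
$c_0>\sup_\Sigma|c|$. For a linear combination $W$ of words, set
\[
\|W\|_*^2=\limsup_{h\to0}\,\sup_\alpha\frac{\|W(x,y)\|_2^2}m
+\sup_{0<|c|\leq c_0}2\pi|c|\,\|W(x_c,y_c)\|_2^2\,.
\]
This seminorm, which may be infinite, is invariant under adjoints.
Multiplication by a word on either side is bounded for it. We need three
estimates, in which $J,J'$ are bounded intervals, $f,g\in C_c^\infty(\R)$ and
$R\to\infty$:
\begin{itemize}
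\item[(a)] $\|\one_J(x)\one_{J'}(y)\|_*^2\leq C|J||J'|$;
\item[(b)] $\|(1-\chi(y/R))f(x)g(y)\|_*\to0$, and likewise with $x$ and $y$
exchanged;
\item[(c)] $\|P^\perp Q(1-\chi(y/R))\eta(x)\|_*\to0$.
\end{itemize}
Consider first the pair $(A/\alpha,B/\beta)$. Estimate (a) follows from
Proposition~\ref{localweyl} applied to smooth majorants. Estimate (b) follows
from Proposition~\ref{local}, \eqref{trnorm} and $\|S\|_2^2\leq\|S\|\|S\|_1$.
Estimate (c) is \eqref{b1}. In the flat model, all three follow from
\eqref{modelHS}. For (c), note that the Fourier transform of
$\one_{t<0}(1-\chi(t/R))$ is bounded by $C/(Rs^2)$ for $s\neq0$.

For $l\geq2$, let $u_l(t)=\one_{t>0}\,\chi(t/l)(1-\chi(lt))$, which belongs to
$C_c^\infty((0,\infty))$. We claim that for every smooth word $G$, as
$l\to\infty$,
\begin{equation}\label{strong}
\|(P^\perp-u_l(x))G\|_*\to0\,,\qquad\|(Q^\perp-u_l(y))G\|_*\to0\,.
\end{equation}
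By symmetry we may assume that $G$ begins with $f(x)g(y)$. For large $l$, the
function $(\one_{t>0}-u_l)f$ is supported in $[0,2/l]$, so the first limit
follows from (a). For the second, write $G=\chi(y/R)G+(1-\chi(y/R))G$. By (b),
the last term is small when $R$ is large. For fixed $R$, (a) gives
$\|(Q^\perp-u_l(y))\chi(y/R)f(x)\|_*\to0$. This proves \eqref{strong}.

The word $Q\chi(y/l)-u_l(-y)$ is a function of $y$ supported in $[-2/l,0]$. By
(a) and (c), $\|K-P^\perp u_l(-y)\eta(x)\|_*\to0$. Let $\kappa>0$. Using
\eqref{strong} once, we find $l$ and $l'$ such that
\[
G_0=u_{l'}(x)u_l(-y)\eta(x)\quad\text{satisfies}\quad\|K-G_0\|_*<\kappa\,.
\]
In particular $\|K\|_*<\infty$. Using \eqref{strong} $2r$ more times, we find a
smooth word $G_r$ with $\|(P^\perp Q^\perp)^rK-G_r\|_*<2\kappa$.

By the Cauchy--Schwarz inequality, replacing the right side of \eqref{KK} by
$G_0^*G_r$ changes $m^{-1}\Tr$ by $O(\kappa)+o(1)$. It also changes $\tau_c$ by
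$O(\kappa)$, uniformly for $0<|c|\leq c_0$. For $c=0$ we have
$\tau_0(G_0^*G_r)=0$, since $u_{l'}\eta=0$. Proposition~\ref{mellin} therefore
gives
\[
\tau_c(G_0^*G_r)=2\pi|c|\,I(F_r)+O(\kappa)\qquad\text{for all }|c|\leq c_0\,.
\]
After a cyclic permutation, Theorem~\ref{universal} applies to $G_0^*G_r$.
Letting $\kappa\to0$, we find that $m^{-1}$ times the trace of \eqref{KK} tends
to $2\pi\Phi\,I(F_r)$. Since $2\pi m=(2\pi h)^{1-n}$, this is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

Estimate \eqref{commbound} is Corollary~\ref{corcomm}. By the normalization of
$\eta$ and since $\|A\|\leq1$,
\[
P=\int_h^1\eta(A/\alpha)^2\,\frac{d\alpha}\alpha+\rho(A)\,,\qquad
0\leq\rho\leq\one_{[-2h,0]}\,.
\]
Together with \eqref{w1}, this gives
\[
\Tr F_r(PQP)=\int_h^1\Tr\big(\eta(A/\alpha)F_r(PQP)\eta(A/\alpha)\big)
\frac{d\alpha}\alpha+O(h^{1-n})\,.
\]
The identity \eqref{KK} holds for every $\alpha$, so by \eqref{b2} the integrand
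is $O(h^{1-n})$ uniformly on $[h,1]$. Proposition~\ref{sharp} evaluates it on
$[h^{1-\varepsilon},h^\varepsilon]$, and the rest of the interval has measure
$2\varepsilon\log(1/h)$ for $d\alpha/\alpha$. Letting $h\to0$ and then
$\varepsilon\to0$ proves \eqref{mainfla} for each $F_r$.

Let $\nu_h$ be the counting measure of the eigenvalues of $PQP$ in $(0,1)$,
divided by $(2\pi h)^{1-n}\log(1/h)$. We have just shown that all moments of the
positive measure $t(1-t)\,d\nu_h$ converge to those of $\Phi\,dt/(4\pi^2)$ on
$[0,1]$. Hence these measures converge weakly. It follows that \eqref{mainfla}
holds for $F\one_{[\kappa,1-\kappa]}$, for every admissible $F$ and every
$\kappa>0$.

The nonzero singular values of $P^\perp QP$ are the numbers $\sqrt{t(1-t)}$,
where $t$ runs over the eigenvalues of $PQP$ in $(0,1)$. By
Corollary~\ref{corcomm} with $q=\gamma$,
\[
\int_{(0,1)\setminus[\kappa,1-\kappa]}|F|\,d\nu_h
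\leq C\kappa^{\gamma/2}\int(t(1-t))^{\gamma/2}\,d\nu_h\leq C'\kappa^{\gamma/2}\,.
\]
Letting $\kappa\to0$ completes the proof.\qed

\section{Applications}\label{appl}

\subsection{Blocks of matrices in Gelfand--Zetlin bases}\label{GZ}

\begin{cor}\label{count}
Assume \textup{(H1)--(H3)}, and let $0<s<t<1$. The number of eigenvalues of
$PQP$ in $[s,t]$ is
\begin{equation}\label{countfla}
(2\pi h)^{1-n}\log(1/h)
\Big(\frac\Phi{4\pi^2}\log\frac{t(1-s)}{s(1-t)}+o(1)\Big)\,.
\end{equation}
If $\{a,b\}$ does not vanish identically on $\Sigma$, then $\|[P,Q]\|\to1/2$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} to $F=\one_{[s,t]}$. If $\Phi\neq0$, then $PQP$ has
eigenvalues tending to $1/2$. The norm of $[P,Q]$ is the maximum of
$\sqrt{u(1-u)}$ over the eigenvalues $u$ of $PQP$.
\end{proof}

Let $M$ be the coadjoint orbit of $U(N)$ through an integral dominant weight
$\lambda$. By the Borel--Weil theorem, $H^0(M,L^p)$ is the irreducible
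representation $\pi_p$ of highest weight $p\lambda$. Let $a$ be a real
$U(k)$-invariant polynomial on $\mathfrak u(k)^*$ for some $k\leq N$, restricted
to $M$. Its rescaled symmetric quantization $A$ is self-adjoint and diagonal in
the Gelfand--Zetlin basis $(e_\nu)$. By Tuynman's formula, it belongs to $\cA$
and has symbol $a$; see \cite[\S\S\,3.1 and 5.1]{Ioos}.

Let $A'$ be a second operator of this kind, let $g\in U(N)$, and set
$B=\pi_p(g)A'\pi_p(g)^{-1}$. Consider the block
\[
\big(\langle\pi_p(g)e_{\nu'},e_\nu\rangle\big)_{\nu,\nu'}\,,\qquad
\langle Ae_\nu,e_\nu\rangle\leq0\,,\quad
\langle A'e_{\nu'},e_{\nu'}\rangle\leq0\,.
\]
The squares of its nonzero singular values are the nonzero eigenvalues of $PQP$.
Under (H2) and (H3), they are therefore distributed in $(0,1)$ according to
\eqref{countfla}.

For example, truncate a Wigner matrix of spin $j$ to the weights $\nu\leq jv$
and $\nu'\leq jv'$, and suppose that the two corresponding circles on the sphere
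cross at two points. Then $n=1$ and $\Phi=2$. The number of squared singular
values in $[s,t]$ is asymptotic to
$\frac{\log j}{2\pi^2}\log\frac{t(1-s)}{s(1-t)}$.

\subsection{Proof of Theorem \ref{fermi}}\label{prooffermi}

Let $K_V\supset\{V\leq\mu+4\epsilon\}$ be a compact set near which $V$ is smooth.
Choose a smooth potential $\widetilde V$, constant outside a compact set, equal
to $V$ near $K_V$ and larger than $\mu+4\epsilon$ outside $K_V$. Put
$\widetilde H=-h^2\Delta+\widetilde V$. Let $\vartheta$ be smooth and
nondecreasing, with $\vartheta(t)=t$ for $t\leq\epsilon$ and
$\vartheta(t)=2\epsilon$ for $t\geq2\epsilon$. Set
\[
A=\vartheta(H-\mu)\,,\qquad\widetilde A=\vartheta(\widetilde H-\mu)\,.
\]
On the spectrum of $\widetilde H-\mu$, the function $\vartheta-2\epsilon$
coincides with an element of $C_c^\infty(\R)$. By the functional calculus
\cite[Thm.~8.7]{DS}, $\widetilde A\in\cA$, with symbol
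$a=\vartheta(|\xi|^2+\widetilde V-\mu)$.

We check that $A-\widetilde A=O(h^\infty)$. Let $E$ and $\widetilde E$ be the
spectral projections of $H$ and $\widetilde H$ on $(-\infty,\mu+2\epsilon]$. They
have rank $O(h^{-n})$, by comparison with a square well. By Agmon's estimates
\cite[Chap.~6]{DS}, the corresponding normalized eigenfunctions are uniformly
$O(h^\infty)$ in $H^1$ outside any fixed neighbourhood of $K_V$. After a cut-off,
each of them is an $O(h^\infty)$-quasimode of the other operator. Hence
$(A-\widetilde A)E$ and $\widetilde E(A-\widetilde A)$ are $O(h^\infty)$. Since
$(A-2\epsilon)(1-E)=0$ and $(1-\widetilde E)(\widetilde A-2\epsilon)=0$, we have
\[
(A-\widetilde A)(1-E)=\widetilde E(A-\widetilde A)(1-E)=O(h^\infty)\,.
\]
Thus $A\in\cA$ has symbol $a$, and $P=\Pi$.

Let $b=b(x)$ be smooth, constant outside a compact set, negative in $\Omega$ and
positive outside $\overline\Omega$, with $|\nabla b|=1$ on $\partial\Omega$. Let
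$B=\Op(b)$ be multiplication by $b$, so that $Q=\one_\Omega$. Assumption (H1)
holds with $\delta_0=\epsilon/2$, and (H2) holds because $dV\neq0$ on
$\{V=\mu\}$. At a point of $\Sigma$ with $\xi\neq0$, (H3) holds because $a$ has a
nonzero $\xi$-derivative and $b$ does not depend on $\xi$. At a point with
$\xi=0$, it is the transversality of $\partial\Omega$ and $\{V=\mu\}$. Finally,
\[
\Phi=\int_{\partial\Omega}\int_{\R^n}
\delta\big(|\xi|^2+\widetilde V(x)-\mu\big)\,|2\,\xi\cdot\nabla b(x)|\,d\xi\,dx
=C_\Omega\,.
\]

The operators $\one_\Omega\Pi\one_\Omega$ and $PQP$ have the same nonzero
eigenvalues, so \eqref{fermifla} follows from Theorem~\ref{main}. Each $s_r$ is
admissible, and $I(s_r)=(1+r)/(24r)$ by \cite{LSS}. This gives
\eqref{entropy}.\qed

\end{document}
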